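\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\PSL{\mathrm{PSL}}
\def\PSp{\mathrm{PSp}}
\def\diag{\mathrm{diag}}
\def\dist{\mathrm{dist}}
\def\tr{\mathsf{t}}

\title{Hitchin representations, negative curvature, and networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper applies planar directed networks to Hitchin components of large
rank. We show that the marked length spectrum of every negatively curved
metric on a closed orientable surface is a uniform limit of rescaled length
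spectra of Hitchin representations. The representations are glued from
boundary measurement matrices of networks, one for each triangle of a
geodesic lamination, with edge weights read off from the metric.
We deduce that the Liouville current and the entropy of the metric are limits
of the corresponding rescaled invariants of Hitchin representations.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\Gamma$ be the fundamental group of a closed oriented surface of genus
at least two. A {\it Hitchin representation\/} $\rho:\Gamma\to\PSL_n(\R)$ is a
deformation of the holonomy of a hyperbolic metric, composed with the
irreducible representation of $\PSL_2(\R)$; see \cite{Hit1, Lab1}.
Its {\it length spectrum\/} assigns to $\gamma\in\Gamma$ the logarithm of the
spectral radius of $\rho(\gamma)$. A Riemannian metric of negative curvature
also has a length spectrum, given by the lengths of closed geodesics.

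Labourie \cite{Lab2} embedded the Hitchin components, for all $n$, and the
space of negatively curved metrics into a single infinite-dimensional space,
which plays the role of a Hitchin component for $n=\infty$; cf.\ \cite{Hit2}.
This picture leads to the problem of describing the limits of Hitchin
representations as $n\to\infty$, and first of all of deciding whether the
metrics are among them. One has to allow rescaling of lengths here, because
the entropy of a Hitchin representation is at most $2/(n-1)$; see \cite{PS}.

We show that {\it every\/} negatively curved metric is such a limit. The
ratio of the two length spectra tends to $1$ uniformly on the whole group,
and the representations can be taken symplectic.

Limits of Hitchin representations have been studied extensively for
{\it fixed\/} $n$. For $n=2$ one gets measured laminations \cite{Bon}.
For $n=3$, flat metrics of cubic differentials and related Finsler metrics
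appear in the work of Ouyang-Tamburelli \cite{OT},
Loftin-Tamburelli-Wolf \cite{LTW}, and Reid \cite{Reid}.
For general $n$, Collier-Li \cite{CL} found the asymptotics of parallel
transport along rays of $n$-differentials, away from the zeros, and
Sagman-Smillie \cite{SS} studied the limiting harmonic maps to buildings.
Burger-Iozzi-Parreau-Pozzetti \cite{BIPP} and Reid \cite{Reid} investigated
the limiting geodesic currents. As far as we know, metrics of variable
curvature have not been obtained as limits before.

Our main tool is the point of view on total positivity developed by
Postnikov \cite{Post}. A totally positive matrix is the matrix of
{\it boundary measurements\/} of a planar directed network. The edge weights
are free parameters, so we can prescribe them geometrically. All minors are
subtraction-free expressions in the weights, so one family of paths is enough
to bound a minor from below. Finally, positivity has a {\it cyclic symmetry,}
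so a network designed for one pair of sides of a triangle also gives positive
matrices for the two other pairs.

We cut the surface into ideal triangles and assign a matrix to each corner.
The passage from such matrices to a representation follows
Fock-Goncharov \cite{FG} and Bonahon-Dreyer \cite{BD}; see \cite{CS} for the
network form of the Fock-Goncharov matrices. The difficulty is that the three
matrices of a triangle determine each other, while each of them has to
reproduce the distances between two sides.

To get around this, we approximate an ideal triangle by a {\it flat
triangle\/} with cone angles divisible by $2\pi/n$. It carries $n$ parallel
covectors. As a geodesic ray sweeps the triangle, the covectors change their
order on the ray and trace a wiring diagram, which is our network. This model
is suggested by \cite{CL, LTW} and by the spectral networks of
Gaiotto-Moore-Neitzke \cite{GMN}, but we use no Higgs bundles.
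We show that logarithms of the boundary measurements converge, after
rescaling, to the {\it Legendre transform\/} of the distance between the
sides. A closed geodesic then selects a nearly optimal path through the
networks, by the angles at which it crosses the sides.

\medskip
We write $[n]$ for $\{1,\dots,n\}$. The symbols $\|M\|$, $\lambda(M)$, and
$M^\tr$ stand for the Euclidean operator norm, the spectral radius, and the
transpose of a matrix $M$. From now on the number $n$ is even.

\section{Networks and positive matrices}
\label{sec:networks}

This section collects the facts about total positivity that we need.
Details can be found in \cite{BFZ, Post}.

\subsection{Boundary measurements}

Consider an acyclic planar directed network with positive edge weights,
$n$ sources on the left, and $n$ sinks on the right. Its {\it boundary
measurement\/} $M_{ij}$ is the sum of weights of paths from the $i$th source
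to the $j$th sink. By the Lindstr\"om lemma, a minor of the matrix $(M_{ij})$
is the sum of weights of families of disjoint paths. Concatenation of
networks corresponds to multiplication of matrices from left to right.

For a set $I\subset[n-1]$ without consecutive elements, a {\it layer\/} of
type $I$ consists of $n$ horizontal wires of weight $1$ and, for each
$i\in I$, an edge of weight $t_i>0$ from wire $i+1$ to wire $i$. Its matrix is
$1+\sum_{i\in I}t_iE_{i+1,i}$, where the $E_{ij}$ are the matrix units.

A lower unitriangular matrix is {\it totally positive\/} if all its minors
are positive, except those that vanish on all lower unitriangular matrices.
We use two standard facts \cite{BFZ}. A product of layers whose types spell a
reduced word of the longest permutation is totally positive. A lower
unitriangular matrix is totally positive as soon as, for each $j$, all
$j\times j$-minors in its last $j$ rows are positive.

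\subsection{Balanced triples}

Let $J$ be the antidiagonal matrix with entries $J_{i,n+1-i}=(-1)^{i-1}$.
It is orthogonal, and $J^2=-1$. A matrix $M$ is {\it symplectic\/} if
$JM^{-1}J^{-1}=M^\tr$. In this case $\|M^{-1}\|=\|M\|$.
A layer is symplectic if its type and its weights are invariant under
$i\mapsto n-i$.

The $j$th {\it corner minor\/} of a matrix is the minor in the last $j$ rows
and the first $j$ columns.

\begin{definition}
A matrix is {\it balanced\/} if it is lower unitriangular, totally positive,
and symplectic, and all its corner minors equal $1$.
\end{definition}

Part (2) of the next lemma is a form of the cyclic symmetry of positivity;
cf.\ \cite[Remark~3.3]{Post} and \cite{BFZ, FG}.

\begin{lemma}
\label{lem:balanced}
{\rm (1)} Let $L$ be a totally positive symplectic lower unitriangular
matrix. There is a positive diagonal symplectic matrix $\delta$, which is a
continuous function of the corner minors of $L$, such that
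$\delta L\delta^{-1}$ is balanced.

{\rm (2)} For a balanced matrix $L_A$, there are unique balanced matrices
$L_B,L_C$ such that
\begin{equation}
\label{eq:triple}
L_A\,J\,L_C\,J\,L_B\,J=-1.
\end{equation}
They depend continuously on $L_A$, and
\begin{equation}
\label{eq:shared}
(L_A)_{i1}=(L_B)_{ni},\qquad (L_B)_{i1}=(L_C)_{ni},\qquad
(L_C)_{i1}=(L_A)_{ni}.
\end{equation}

{\rm (3)} The set of balanced matrices is path connected.
\end{lemma}

We will call $(L_A,L_B,L_C)$ a {\it balanced triple.}

\begin{proof}
(1) The $j\times j$-minors of $LJ$ in the last $j$ columns equal the
corresponding minors of $L$ in the first $j$ columns, so they are positive.
Thus $LJ=UHL'$, where $U$ is upper unitriangular, $L'$ is lower unitriangular,
and $H$ is diagonal. The product of the last $j$ entries of $H$ is the $j$th
corner minor of $L$. The factors are symplectic, by the uniqueness of this
decomposition. Take $\delta=H^{-1/2}$. Then
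$\delta L\delta^{-1}J=\delta LJ\delta$ has trivial diagonal factor.

(2) Relation \eqref{eq:triple} says that $L_AJ=L_B^\tr L_C^{-1}$. So we must
take $L_B=U^\tr$ and $L_C=(L')^{-1}$, where $L_AJ=UL'$. The minors of $L_B$ in
the last $j$ rows equal the minors of $L_A$ in the first $j$ columns. Hence
$L_B$ is totally positive, and its corner minors are the leading principal
minors of $L_A$, which equal $1$. The case $j=1$ gives the first identity in
\eqref{eq:shared}. The remaining claims follow because \eqref{eq:triple} is
invariant under cyclic shifts of $(A,B,C)$.

(3) For $t\in[0,1]$, let $L(t)$ be obtained from $L$ by multiplying the
entries $L_{ij}$, $i>j$, by $t^{i-j}$. For balanced $L$ and $\tilde L$, the
matrices $L(t)\tilde L(1-t)$ are totally positive and symplectic. Apply (1).
\end{proof}

\begin{example}
\label{ex:pascal}
For $n=2$, the only balanced matrix is
$L=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, and
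$(LJ)^3=-1$. Let $\iota_n$ be the $(n-1)$st symmetric power, written in the
basis $\binom{n-1}{i-1}^{1/2}x^{n-i}y^{i-1}$. It sends $J$ to $J$, and it
sends $(L,L,L)$ to a balanced triple of rescaled Pascal matrices.
\end{example}

\section{Hitchin representations}
\label{sec:main}

In this section we state the main result and two of its consequences.
\medskip

Fix a closed oriented surface $\Sigma$ with a smooth Riemannian metric $g$ of
curvature at most $-\kappa^2<0$. Let $\Gamma=\pi_1(\Sigma)$. For
$\gamma\in\Gamma\setminus\{1\}$, let $\ell_g(\gamma)$ be the length of the
closed geodesic in the free homotopy class of $\gamma$.

\begin{definition}
A homomorphism $\Gamma\to\PSL_n(\R)$ is a {\it Hitchin representation\/} if
it can be joined by a continuous path of homomorphisms to $\iota_n\circ\rho$,
where $\rho:\Gamma\to\PSL_2(\R)$ is discrete and faithful.
\end{definition}

\begin{theorem}
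\label{th:main}
There are Hitchin representations
$\rho_n:\Gamma\to\PSp_n(\R)\subset\PSL_n(\R)$ and numbers $T_n>0$, for
$n=2,4,6,\dots$, such that
$$
\lim_{n\to\infty}\ \sup_{\gamma\ne1}\
\left|\frac{\log\lambda(\rho_n(\gamma))}{T_n\,\ell_g(\gamma)}-1\right|=0.
$$
\end{theorem}

The representations come from Propositions~\ref{prop:hitchin}
and~\ref{prop:entries}. We finish the proof in Section~\ref{sec:geodesics}.

The {\it entropy\/} of a length spectrum is the exponential growth rate of
the number of conjugacy classes of length at most $R$. For the metric $g$, it
is the topological entropy of the geodesic flow. Uniformity in
Theorem~\ref{th:main} immediately gives the following claim.

\begin{corollary}
The entropy of $\rho_n$, multiplied by $T_n$, tends to the entropy of $g$.
\end{corollary}

Let $i(\cdot,\cdot)$ be the intersection form on geodesic currents \cite{Bon}.
A current is determined by its intersection numbers with closed curves, and
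the {\it Liouville current\/} $\mu_g$ satisfies
$i(\mu_g,\gamma)=\ell_g(\gamma)$; see \cite{Otal}. A Hitchin representation
$\rho$ has a current $\mu_\rho$ with
$i(\mu_\rho,\gamma)=\log\lambda(\rho(\gamma))+\log\lambda(\rho(\gamma)^{-1})$;
see \cite{Lab2, MZ}.

\begin{corollary}
The currents $\mu_{\rho_n}/(2T_n)$ converge to $\mu_g$. Thus the closure of
the union of all Hitchin components in the space of projective currents
contains every negatively curved metric.
\end{corollary}

\begin{proof}
These currents have bounded intersection with a filling curve, so they lie in
a compact set \cite{Bon}. The intersection form is continuous, so every limit
point has the same intersection numbers with closed curves as $\mu_g$.
\end{proof}

\section{From triangles to representations}
\label{sec:gluing}

In this section we glue balanced triples into a Hitchin representation.
This is a variant of the constructions in \cite{FG, BD}, in which the shears
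are supplied by the metric~$g$.

\subsection{Ideal triangles}

Cut $\Sigma$ into pairs of pants along closed geodesics, and cut each pair of
pants into two ideal triangles along three geodesics spiraling to its
boundary; cf.\ \cite[\S3.9]{Thur}. The lifts of all these geodesics to the
universal cover $\tilde\Sigma$ are the {\it leaves,} and the lifts of the
closed ones are the {\it closed leaves.}
We use the letter $K$ for positive constants that depend only on $g$ and on
this decomposition.

The closed leaves cut $\tilde\Sigma$ into {\it regions,} which are adjacent
to each other in the pattern of a tree. The triangles inside a region also
form a tree. Leaves accumulate only on closed leaves. On either side of a
closed leaf $e$ they do so in a {\it fan\/} $e_0,e_1,e_2,\dots$. All leaves of
the fan share one endpoint with $e$, consecutive leaves are sides of a
triangle, and a generator of the stabilizer of $e$ sends $e_k$ to $e_{k+2}$.
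This generator translates $e$ away from the common endpoint.

Consider a triangle with ideal vertices $A,B,C$ in the counterclockwise
order. Let $b_A,b_B,b_C$ be the Busemann functions, tending to $-\infty$ at
these vertices. There is a unique way to normalize them so that $b_A+b_B=0$
on $AB$, and likewise on the two other sides. Then $b_A+b_B\geq0$ everywhere.
We parametrize the oriented side $AB$ by $s=b_A$, and denote its points by
$AB(s)$. Thus $AB(s)=BA(-s)$. The points with $s=0$ are the three
{\it marked points\/} of the triangle.

For the corner $A$, define
$$
d(s,s'):=\dist(AB(s),AC(s')).
$$
This function is smooth and convex on $\R^2$; see \cite[II.2.2]{BH}. We have
\begin{equation}
\label{eq:d}
d(s,s')\geq\max(|s-s'|,\,s+s'),\qquad
d(-r,-r)\leq Ke^{-\kappa r}\quad\text{for }r\geq0.
\end{equation}
The first inequality holds because $b_A$ and $b_C$ are $1$-Lipschitz, while
$b_C(AB(s))\geq s$ and $b_C(AC(s'))=-s'$. For the second one, comparison with
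constant curvature shows that the horocyclic arc $b_A=-r$ in the triangle has
length at most $Ke^{-\kappa r}$. It follows that the part $b_A\leq-r$ of the
triangle has area at most $Ke^{-\kappa r}$.

\subsection{Transport}

Pick numbers $T>0$ and $p_1>\dots>p_n$ with $p_{n+1-i}=-p_i$. Let
$$
D(s):=\diag(e^{Tp_1s},\dots,e^{Tp_ns}),
\qquad\text{so that}\quad JD(s)J^{-1}=D(-s).
$$
Also assign a balanced triple to the corners of each triangle, invariantly
under $\Gamma$.

A {\it frame\/} is a point of a leaf together with an orientation of the leaf.
We define the {\it transport\/} $M(f,f')\in\PSp_n(\R)$ between two frames by
the condition $M(f,f')M(f',f'')=M(f,f'')$ and the following rules.
\begin{enumerate}
\item Sliding forward along a leaf by distance $s$ has transport $D(s)$.
\item Reversing the orientation has transport $J$.
\item The transport from the frame $AB(0)$ to the frame $AC(0)$ is $L_A$.
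\item The transport is continuous as the leaves of a fan approach a closed leaf.
\end{enumerate}

Rules (1)--(3) are consistent in one triangle by \eqref{eq:triple}, and
therefore in one region. For rule (4), take a fan with common endpoint $A$.
Let $f_k$ and $f$ be the frames on $e_k$ and $e$ that lie on a fixed horocycle
at $A$ and point away from $A$. Then
$$
M(f_k,f_{k+1})=D(r_k)\,L^{\pm1}D(-r_k),
$$
where $L$ is one of finitely many corner matrices, and $r_{k+2}-r_k$ is the
length of the closed geodesic covered by $e$. These matrices tend to $1$
exponentially fast. So we can set $M(f_0,f):=\lim M(f_0,f_k)$. A different
horocycle gives a definition that agrees with this one and with rule (1).
Since the regions form a tree, the transport is now well defined for all
pairs of frames. It is invariant under $\Gamma$. Thus
$$
\rho(\gamma):=M(f,\gamma f)
$$
is a representation. Up to conjugation, it does not depend on the frame $f$.

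\begin{proposition}
\label{prop:hitchin}
The representation $\rho$ is a Hitchin representation.
\end{proposition}

\begin{proof}
First let $n=2$ and $Tp_1=1/2$. Replace each triangle by a hyperbolic ideal
triangle, and glue the sides according to their parametrizations. Going once
around a spiral shifts the horocycles by the $g$-length of the closed
geodesic. So the completion of each pair of pants is a hyperbolic pair of
pants with geodesic boundary \cite[\S3.9]{Thur}, and the horocycles identify
this boundary isometrically with the original one. Gluing the pants, we get a
hyperbolic metric on $\Sigma$.
Rules (1)--(3) describe the geodesic flow, the reversal, and the horocycle flow
for time $1$ on the unit tangent bundle $\PSL_2(\R)$. The horocyclic arc
between two marked points of a hyperbolic ideal triangle has length $1$. Thus
$\rho$ is the holonomy of this metric.

For general $n$, the limits in rule (4) converge locally uniformly in the
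triples and in the numbers $Tp_i$. So $\rho$ depends continuously on these
data. By Lemma~\ref{lem:balanced}, we can deform all triples to the triple of
Example~\ref{ex:pascal}. We can also deform $Tp_i$ linearly to $(n+1-2i)/2$.
The resulting representation is the composition of $\iota_n$ with the above
holonomy.
\end{proof}

In the rest of the paper we take
\begin{equation}
\label{eq:p}
p_i:=\cos\theta_i,\qquad \theta_i:=\frac{(2i-1)\pi}{2n},\qquad i\in[n].
\end{equation}
Note that $p_i-p_{i+1}=2\sin\frac{i\pi}{n}\sin\frac{\pi}{2n}\geq4/n^2$.

\section{Flat triangles}
\label{sec:flat}

In this section we concentrate the curvature of an ideal triangle in finitely
many cone points.
\medskip

\begin{definition}
A {\it flat triangle of order $n$} is a disk glued from finitely many
Euclidean triangles, with three distinguished boundary vertices
$z_A,z_B,z_C$, such that
\begin{enumerate}
\item The total angle is at least $2\pi$ at each interior vertex, and at least
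$\pi$ at each boundary vertex other than $z_A,z_B,z_C$.
\item The total angle at every vertex is a multiple of $2\pi/n$.
\end{enumerate}
We attach a half-line, called a {\it tail,} to each of $z_A,z_B,z_C$.
The {\it singular points\/} are $z_A,z_B,z_C$ and the vertices where the
inequality in (1) is strict.
\end{definition}

A flat triangle is a CAT(0) space \cite[II.5]{BH}. In particular, local
geodesics are geodesics, and the intersection of two geodesics is connected.
Let $A,B,C$ be the ends of the tails. The {\it side\/} $AB$ is the geodesic
line formed by two tails and the boundary arc from $z_A$ to $z_B$. There is a
unique way to mark one point on each of the three arcs so that each of
$z_A,z_B,z_C$ is equidistant from the two adjacent marked points. We
parametrize the oriented sides by arc length from the marked points. Each
corner now has a convex function $d^\flat(s,s')$, defined in the same way as
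$d(s,s')$.

\begin{lemma}
\label{lem:approx}
There are numbers $R_n\to\infty$ with the following property. For each ideal
triangle and each large even $n$, there is a flat triangle of order $n$ such
that, at all three corners,
$$
|d^\flat(s,s')-d(s,s')|\leq R_n^{-3}\quad\text{for all }s,s',
\qquad\text{and}\qquad d^\flat(-2R_n,-2R_n)=0.
$$
\end{lemma}

\begin{proof}
There are finitely many triangles modulo $\Gamma$. So it is enough to fix a
large $R$ and to find the flat triangles, with $R$ in place of $R_n$, for all
sufficiently large even $n$.

Take the geodesic triangle with vertices $AB(-R)$, $BC(-R)$, $CA(-R)$, and
attach tails to it. By \eqref{eq:d} and convexity, its three sides stay within
distance $Ke^{-\kappa R}$ of the parts $|s|\leq R$ of the ideal sides. A path
in the ideal triangle can leave the cusp $b_A\leq-R$ only through a horocyclic
arc of length at most $Ke^{-\kappa R}$. Thus the distance functions of the two
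triangles differ by at most $Ke^{-\kappa R}$.

Now subdivide the compact triangle into small geodesic triangles, and replace
each of them by the Euclidean triangle with the same side lengths. For a
suitable fine subdivision, this changes the distances arbitrarily little
\cite{AZ}. All angles strictly increase, because the curvature is negative.
So the inequalities in condition (1) hold strictly.

It remains to get condition (2). As in \cite{Luo}, multiply the length of each
edge $uv$ by $e^{x_u+x_v}$. The differential, at $x=0$, of the angle at $u$ in
a triangle $uvw$ is $(x_v-x_u)\cot\angle w+(x_w-x_u)\cot\angle v$. So the
differential of the vector of total angles is the symmetric matrix of the form
$-2\int|\nabla x|^2$, where $x$ is extended linearly to the triangles. Its
kernel consists of the constants. Hence small values of $x$ realize all nearby
vectors of total angles with the same sum. This sum is a multiple of $\pi$.
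For large even $n$, one of these vectors consists of multiples of $2\pi/n$.
\end{proof}

\section{The network of a flat triangle}
\label{sec:sweep}

In this section we fix a flat triangle of order $n\geq4$ and construct a
balanced triple that measures distances in it. Here ``bounded'' and $O(1)$
refer to bounds that may depend on the flat triangle and on $n$, but not on
$T$ or on the points under consideration.
\medskip

Given a balanced triple, rules (1)--(3) of Section~\ref{sec:gluing} define the
transport between frames on the sides of the flat triangle. Let us say that a
geodesic segment between two sides is {\it generic\/} if it contains no
singular points, its interior lies in the interior of the disk, and it has no
subsegment in common with a geodesic starting at $z_A$.

\begin{proposition}
\label{prop:flat}
For each $T>0$ there is a balanced triple such that, for any frames $f,f'$ at
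points $y,y'$ of the sides,
$$
\log\|M(f,f')\|\leq T\,\dist(y,y')+O(1).
$$
If the segment from $y$ to $y'$ is generic, then also
$$
\log\|M(f,f')\|\geq T\cos(\pi/n)\,\dist(y,y')-O(1).
$$
\end{proposition}

The proof occupies the rest of the section.

\subsection{Rays and sectors}

Glue a Euclidean half-plane to the side $BC$, and call the resulting CAT(0)
space $Y$. Apart from the tail at $z_A$, it is a surface bounded by parts of
$AB$ and $AC$. All its cone angles are multiples of $2\pi/n$. So its
nonsingular part carries a parallel field of $n$-element sets of unit
covectors, which form a regular $n$-gon. We choose it so that the direction of
one side makes the angle $\pi/(2n)$ with one of the covectors. Then the same
is true for all sides, in both directions.

For a tangent vector $v$, let $\sigma_1(v)\geq\dots\geq\sigma_n(v)$ be the
values of the covectors on $v$. Then $\sigma_{n+1-i}=-\sigma_i$, and
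$\sigma_i(v)=p_i$ for a unit vector along a side. We use the last formula on
the tail at $z_A$ as well. Call $v$ {\it critical\/} if two of the values
coincide. Three values never coincide for $v\ne0$.

Measure directions in the half-plane by the angle $\psi\in[0,\pi]$, where
$\psi=0$ points to $B$ and $\psi=\pi$ points to $C$. The critical directions
are $\theta_1,\dots,\theta_n$. Put $\theta_0=0$ and $\theta_{n+1}=\pi$. For
$l\in[n]$, let $I_l$ be the set of $i$ such that $\sigma_i=\sigma_{i+1}$ in
the direction $\theta_l$. When $\psi$ passes through $\theta_l$, the covectors
in the positions $i$ and $i+1$ are swapped, for all $i\in I_l$. Each pair of
covectors is swapped exactly once. Thus $I_1,\dots,I_n$ spell a reduced word
of the longest permutation.

\begin{example}
For $n=4$, the sets $I_l$ are $\{2\},\{1,3\},\{2\},\{1,3\}$, in this or in the
opposite order.
\end{example}

Let $\omega_\psi$ be the geodesic that comes from $A$ along the tail and ends
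in the half-plane in the direction $\psi$. We call it a {\it ray.} Thus
$\omega_0=AB$ and $\omega_\pi=AC$. Two rays share an initial part and never
meet again. The rays cover $Y$, because every geodesic from $A$ can be
extended. For $0\leq l\leq n$, let $Y_l$ be the union of the rays with
$\theta_l\leq\psi\leq\theta_{l+1}$. It is a convex set, which consists of a
common initial part and a two-dimensional {\it sector.} The apex of the sector
is a singular point. The ray $\omega_{\theta_l}$ separates
$Y_0\cup\dots\cup Y_{l-1}$ from $Y_l\cup\dots\cup Y_n$.

\begin{lemma}
\label{lem:sector}
The sector of $Y_l$ has no singular points in its interior, so the angle
$\psi$ extends to it by parallel transport. Inside the sector, all rays have
directions in $[\theta_l,\theta_{l+1}]$. The direction of the boundary ray
$\omega_{\theta_{l+1}}$ weakly increases and stays in $(\theta_l,\theta_{l+1}]$.
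The direction of $\omega_{\theta_l}$ weakly decreases and stays in
$[\theta_l,\theta_{l+1})$.
\end{lemma}

\begin{proof}
Apply the Gauss-Bonnet formula to the sector between two rays $\omega_\psi$ and
$\omega_{\psi'}$, $\psi<\psi'$. It expresses $\psi'-\psi$ as the sum of the
apex angle, the excesses over $\pi$ of the inner angles on the boundary, and
the excesses over $2\pi$ of the interior cone angles. The apex angle is
positive, and the excesses are nonnegative. An interior singular point would
contribute at least $2\pi/n$, whereas $\theta_{l+1}-\theta_l\leq\pi/n$. This
proves the first claim. The boundary rays can turn only away from the sector,
which gives the last two claims. For an intermediate ray $\omega_\psi$, use
the same argument for the sector between $\omega_{\theta_l}$ and $\omega_\psi$.
\end{proof}

For $y\in Y$, let $h_i(y)$ be the integral of $\sigma_i(\dot\omega)$ from $z_A$
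to $y$ along a ray $\omega$ through $y$. By Lemma~\ref{lem:sector}, on the
sector of $Y_l$ the differentials $dh_1,\dots,dh_n$ are our parallel
covectors, listed in their order for the directions in
$(\theta_l,\theta_{l+1})$. In particular, each $h_i$ is $1$-Lipschitz on $Y_l$.
The {\it gaps\/} $q_i:=h_i-h_{i+1}$ weakly increase along the rays, and
$q_{n-i}=q_i$.

\subsection{Edge weights}

For $l\in[n]$, let $y_l$ be the point where $\omega_{\theta_l}$ leaves the side
$BC$ and enters the open half-plane. Our network is the concatenation of the
symplectic layers
$$
X_l:=1+\sum_{i\in I_l}e^{-Tq_i(y_l)}E_{i+1,i},\qquad l=1,\dots,n.
$$
Let $\Lambda(y):=\diag(e^{Th_1(y)},\dots,e^{Th_n(y)})$. The gauge
transformation by $\Lambda(y)$ turns $X_l$ into the layer
$$
X_l(y):=\Lambda(y)^{-1}X_l\,\Lambda(y)
=1+\sum_{i\in I_l}e^{T(q_i(y)-q_i(y_l))}E_{i+1,i}.
$$
For $i\in I_l$, the gap $q_i$ is constant on $\omega_{\theta_l}$ after $y_l$.
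Therefore {\it all weights of $X_l(y)$ are at most $1$ when
$y\in\omega_{\theta_l}$.}

For $y\in Y_l$ and $y'\in Y_m$ with $l\leq m$, define
\begin{equation}
\label{eq:Q}
Q(y,l;\,y',m):=\Lambda(y)^{-1}X_{l+1}\cdots X_m\,\Lambda(y').
\end{equation}
For $l>m$, we take the inverse of $Q(y',m;\,y,l)$.

\begin{lemma}
\label{lem:Q}
The two estimates of Proposition~\ref{prop:flat} hold for the matrices
$Q(y,l;\,y',m)$.
\end{lemma}

\begin{proof}
The matrices are symplectic, so we may assume that $l\leq m$. The segment from
$y$ to $y'$ contains points $x_{l+1},\dots,x_m$, in this order, with
$x_k\in\omega_{\theta_k}$. Put $x_l=y$ and $x_{m+1}=y'$. Then \eqref{eq:Q} is
the alternating product of the diagonal matrices
$\Lambda(x_k)^{-1}\Lambda(x_{k+1})$ and the layers $X_k(x_k)$. Their norms are
at most $e^{T\dist(x_k,x_{k+1})}$ and $2$, respectively. This gives the upper
bound.

In particular, changing $l$ and $m$ for fixed $y$ and $y'$ changes the norm
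by a bounded factor. For a generic segment, we may thus assume that $Y_l$ and
$Y_m$ contain the first and the last open sector that it visits. We may again
assume that $l\leq m$. The segment crosses each ray at most once, so it visits
the sectors in increasing order. Let $\xi$ be one of our covectors with the
largest value on the direction of the segment. This value is at least
$\cos(\pi/n)$. In each sector, $\xi=dh_i$ for some $i$. We claim that these
indices trace a path in the network that uses only edges of weight $1$ in the
layers $X_k(x_k)$. This path has weight
$\exp(T\int\xi)$, which gives the lower bound.

Suppose that the segment passes from the sector of $Y_k$ to the sector of
$Y_{k'}$ at a point $x$. Since $x$ is nonsingular, all rays through $x$ have the
same direction $v$ there. If $v$ is not critical, then the covectors have the
same order in both sectors, and the path stays on its wire.

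If $v$ is critical, then, by Lemma~\ref{lem:sector}, it has the angle
$\theta_{k+1}$ in the first sector and the angle $\theta_{k'}$ in the second
one. So the two orders differ by the swaps $(i,i+1)$, $i\in I_{k+1}$. Moreover,
$\omega_{\theta_{k+1}}$ keeps its direction after $x$, so all weights of
$X_{k+1}(x)$ equal $1$. Two swapped covectors are mirror images of each other
with respect to $v$. The one that moves from position $i+1$ to position $i$
points into the second sector, so it has the larger value on the segment.
Thus $\xi$ either keeps its position or moves along an edge of this layer.
\end{proof}

\begin{lemma}
\label{lem:minors}
Let $y\in Y_l$ precede $y'\in Y_m$ on the side $BC$, where $y$ lies between
$y_l$ and $y_{l+1}$, $y'$ lies between $y_m$ and $y_{m+1}$, and $l\leq m$.
Here $y_0=B$ and $y_{n+1}=C$. Then all $j\times j$-minors of $Q(y,l;\,y',m)$ are
at most
$$
O(1)\cdot e^{T(p_1+\dots+p_j)\dist(y,y')}.
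$$
If $l=0$ and $m=n$, then the $j$th corner minor is at least
$e^{T(p_1+\dots+p_j)\dist(y,y')}$.
\end{lemma}

\begin{proof}
Use the factorization from the previous proof with $x_k=y_k$. The layers have
weights $1$. The diagonal matrices are obtained from $D(\dist(x_k,x_{k+1}))$ by
permuting the entries. This proves the first claim.

Take the $j$ covectors with the largest values in the direction $\psi=\pi$.
They occupy the last $j$ positions in $Y_0$ and the first $j$ positions in
$Y_n$. Each pair is swapped only once. So, when one of these covectors is
swapped with a covector outside this set, it moves from a position $i+1$ to the
position $i$. Thus the sets of their positions trace a family of $j$ disjoint
paths, which has the needed weight.
\end{proof}

\subsection{The third side}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
Let $L:=Q(AB(0),0;\,AC(0),n)$. It is a totally positive symplectic lower
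unitriangular matrix, since $\Lambda(AB(0))=\Lambda(AC(0))$. We have
$$
Q(AB(s),0;\,AC(s'),n)=D(-s)\,L\,D(s').
$$
For large $s$ and $s'$, these two points lie on $BC$ at distance $s+s'$. The
$j$th corner minor of the right-hand side is that of $L$ times
$e^{T(p_1+\dots+p_j)(s+s')}$. By Lemma~\ref{lem:minors}, the corner minors of
$L$ lie between $1$ and $O(1)$. By Lemma~\ref{lem:balanced}, there is a
diagonal matrix $\delta$, with $\delta^{\pm1}$ bounded, such that
$L_A:=\delta L\delta^{-1}$ is balanced. Complete it to a balanced triple.

Replace all matrices $Q$ by their conjugates $\delta Q\delta^{-1}$. This
affects the above estimates only by bounded factors. The transport between
frames on $AB$ and $AC$ is now given by $Q$.

Let $y$ be a point of $BC$ between $y_l$ and $y_{l+1}$, and let $f$ be the frame
at $y$ directed towards $C$. Take a point $y^+$ after $y$ on the tail at $z_C$,
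with its frame $f^+$ on $AC$. Take a point $y^-$ before $y$ on the tail at
$z_B$, with its frame $f^-$ on $BA$. Put
$$
Q^+:=Q(y,l;\,y^+,n),\qquad Q^-:=J\,Q(y^-,0;\,y,l),\qquad G:=Q^+M(f^+,f).
$$
The matrix $G$ converts the pair $(y,l)$ into the frame $f$. By
Lemma~\ref{lem:Q}, it remains to show that $G$ is bounded. Its inverse is then
bounded as well.

Up to sign, we have $Q^+=G\,M(f,f^+)$ and $Q^-=M(f^-,f)\,G^{-1}$. The matrix
$M(f,f^+)$ comes from $L_C^\tr$, so it is upper triangular with the diagonal
$D(\dist(y,y^+))$. The matrix $M(f^-,f)$ comes from $L_B^{-1}$, so it is lower
triangular with the diagonal $D(\dist(y^-,y))$. Let $v_1,\dots,v_n$ be the
columns of $G$, and let $\phi_1,\dots,\phi_n$ be the rows of $G^{-1}$. Then
Lemma~\ref{lem:minors} shows that $v_1\wedge\dots\wedge v_j$ and
$\phi_1\wedge\dots\wedge\phi_j$ are bounded, for all $j$. Finally, $\pm v_j$ is
the contraction of $v_1\wedge\dots\wedge v_j$ with
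$\phi_1\wedge\dots\wedge\phi_{j-1}$. So it is bounded.
\end{proof}

\section{Legendre transform}
\label{sec:legendre}

Proposition~\ref{prop:flat} controls the norms of our matrices. In order to
multiply the matrices, we need to control their individual entries. In this
section we do this using total positivity.
\medskip

For a corner of an ideal triangle and for $-1\leq p\leq p'\leq1$, define
$$
W(p,p'):=\inf_{s,s'}\,\bigl(d(s,s')+ps-p's'\bigr).
$$
The linear form $p's'-ps$ is a convex combination of $s-s'$, $s'-s$, and $s+s'$.
So \eqref{eq:d} gives
\begin{equation}
\label{eq:W}
0\leq W(p,p')\leq r(p'-p)+Ke^{-\kappa r}\qquad\text{for all }r\geq0.
\end{equation}
It also shows that the infimum is attained when $-1<p<p'<1$. The function $W$
is finite, concave, and upper semicontinuous on a triangle. Hence it is
continuous \cite[Theorem~10.2]{Rock}.

\begin{proposition}
\label{prop:entries}
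For all large even $n$, one can choose $T=T_n\geq n^4$ and a
$\Gamma$-invariant family of balanced triples as follows. For the matrix $L$ at
any corner, the numbers $W_n(i,j):=T^{-1}\log L_{ij}$, $i\geq j$, satisfy
\begin{enumerate}
\item $|W_n(i,j)|\leq K\,(p_j-p_i)^{3/4}$;
\item $\max_{i\geq j}|W_n(i,j)-W(p_i,p_j)|\to0$ as $n\to\infty$.
\end{enumerate}
\end{proposition}

Take the flat triangles from Lemma~\ref{lem:approx} and their triples from
Proposition~\ref{prop:flat}. Choose $T\geq n^4$ so large that all terms $O(1)$
in that proposition are at most $T/n^2$ in absolute value. We verify (1) and
(2) for this choice with the help of two lemmas.

\begin{lemma}
\label{lem:holder}
For $i\geq j$ and $i'\geq j'$, we have
$$
|W_n(i,j)-W_n(i',j')|\leq K\,|p_i-p_{i'}|^{3/4}+K\,|p_j-p_{j'}|^{3/4}.
$$
\end{lemma}

\begin{proof}
Let us first bound $W_n(i,j)$ from above. Assume that $i>j$. Write $R=R_n$ and
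$t=p_j-p_i\geq n^{-2}$. Proposition~\ref{prop:flat} for the matrix
$D(r)LD(-r)$ gives
$$
W_n(i,j)\leq d^\flat(-r,-r)+(r+1)\,t.
$$
If $t\leq R^{-4}$, take $r=2R$, so that the first term vanishes. Otherwise take
$r=t^{-1/4}$, so that the first term is at most
$Ke^{-\kappa r}+R^{-3}\leq Kt^{3/4}$. In both cases,
\begin{equation}
\label{eq:upper}
W_n(i,j)\leq K\,(p_j-p_i)^{3/4}.
\end{equation}

Now we use all three corners. For $j<j'\leq i$, the nonnegativity of
$2\times2$-minors and \eqref{eq:shared} give
$$
(L_A)_{j'j}\ \geq\ \frac{(L_A)_{ij}}{(L_A)_{ij'}}\ \geq\
\frac{(L_A)_{nj}}{(L_A)_{nj'}}\ =\ \frac{(L_C)_{j1}}{(L_C)_{j'1}}\ \geq\
\frac1{(L_C)_{j'j}}.
$$
Similarly, for $j\leq i<i'$,
$$
(L_A)_{i'i}\ \geq\ \frac{(L_A)_{i'j}}{(L_A)_{ij}}\ \geq\
\frac{(L_A)_{i'1}}{(L_A)_{i1}}\ =\ \frac{(L_B)_{ni'}}{(L_B)_{ni}}\ \geq\
\frac1{(L_B)_{i'i}}.
$$
Together with \eqref{eq:upper}, this proves the claim when $i=i'$ or $j=j'$.
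In general, pass through the pair $(\max(i,i'),\min(j,j'))$.
\end{proof}

Define the convex function
$$
N_n(s,s'):=\max_{i\geq j}\,\bigl(W_n(i,j)-p_is+p_js'\bigr).
$$
It is $1$-Lipschitz in each variable. It differs from
$T^{-1}\log\|D(-s)LD(s')\|$ by at most $T^{-1}\log n$.

We will use the following fact \cite[Theorem~24.5]{Rock}. If finite convex
functions converge pointwise to a differentiable function, then their
subgradients at points $x_n\to x$ converge to its gradient at $x$.

\begin{lemma}
\label{lem:N}
The functions $N_n$ converge pointwise to $d$.
\end{lemma}

\begin{proof}
The inequality $\limsup N_n\leq d$ follows from Proposition~\ref{prop:flat}
and Lemma~\ref{lem:approx}. Fix $s,s'$ and $\eta>0$. Choose $s_n\to s$ so that
$y=AB(s_n)$ is a nonsingular boundary point of the $n$th disk. Join $y$ by
geodesics to the two points $AC(s'\pm\eta)$. By the first variation formula,
their initial angles with $AB$ have the cosines
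$-\partial_sd^\flat(s_n,s'\pm\eta)$. These numbers converge to
$-\partial_sd(s,s'\pm\eta)$. The two limits are different, because in
$\tilde\Sigma$ the geodesics from $AB(s)$ to different points of $AC$ have
different directions.

So, for large $n$, the two geodesics leave $y$ in different directions. All but
countably many directions between them give generic segments. Such a segment
cannot meet either geodesic again, so it ends at a point $AC(s_n')$ with
$|s_n'-s'|\leq\eta$. The lower bound in Proposition~\ref{prop:flat} now gives
$\liminf N_n(s,s')\geq d(s,s')-2\eta$. The same argument applies to the corners
$B$ and $C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:entries}]
Part (1) follows from Lemma~\ref{lem:holder}, since $W_n(i,i)=0$.

Let $-1<p<p'<1$, and let $(s,s')$ attain the infimum in the definition of
$W(p,p')$. Then $d$ has the gradient $(-p,p')$ at $(s,s')$. Let $(i_n,j_n)$
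attain the maximum in the definition of $N_n(s,s')$. Then $(-p_{i_n},p_{j_n})$
is a subgradient of $N_n$ at this point. By Lemma~\ref{lem:N}, we get
$(p_{i_n},p_{j_n})\to(p,p')$ and
$$
W_n(i_n,j_n)=N_n(s,s')+p_{i_n}s-p_{j_n}s'\ \longrightarrow\ W(p,p').
$$
Such points $(p,p')$ are dense in the domain of the continuous function $W$,
and the $W_n$ are equicontinuous by Lemma~\ref{lem:holder}. This implies (2).
\end{proof}

\section{Following a geodesic}
\label{sec:geodesics}

In this section we prove Theorem~\ref{th:main}. For large $n$, let $\rho_n$ be
the representation defined by the data of Proposition~\ref{prop:entries}. It is
a Hitchin representation by Proposition~\ref{prop:hitchin}. For the remaining
values of $n$, any data will do.
\medskip

If the axis of $\gamma$ is a leaf, then $\rho_n(\gamma)$ is conjugate to
$D(\ell_g(\gamma))$, and the ratio in Theorem~\ref{th:main} equals
$p_1=\cos\frac{\pi}{2n}$. So let us assume that the axis is transverse to the
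leaves. Orient each leaf that it crosses from left to right. Take a fundamental
segment of the axis that starts at a frame $f$ on a nonclosed leaf. The
triangles cut it into countably many {\it arcs\/} $a$, whose lengths $|a|$ add up
to $\ell_g(\gamma)$. The arcs accumulate only at the finitely many crossings
with closed leaves.

If the two sides joined by an arc meet on its left, then the arc goes from a
frame $AB(s)$ to a frame $AC(s')$. Its transport is
$$
F_a=D(-s)\,L_A\,D(s').
$$
If the two sides meet on its right, then the reversed arc is of this kind, and
the identity $JL^{-1}J^{-1}=L^\tr$ shows that $F_a$ is the transpose of the
matrix of the reversed arc. Reversing both the arc and the leaves preserves the
angles between them. So it is enough to write all estimates for arcs of the
first kind.

All matrices $F_a$ have nonnegative entries. By rule (4), the matrix
$F_\gamma:=M(f,\gamma f)$, which is conjugate to $\rho_n(\gamma)$, is the limit of
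the finite ordered products of the $F_a$, where we omit the arcs in shrinking
neighborhoods of the closed leaves.

Define the {\it depth\/} of an arc as $r=r(a):=\max(0,\min(-s,-s'))$.

\begin{lemma}
\label{lem:count}
The number of arcs of depth at most $R$ is at most $K(R+1)\,\ell_g(\gamma)$.
Consequently, for $0<\epsilon\leq1$,
$$
\sum_a\min\bigl(\epsilon,\,(1+r(a))^{-3}\bigr)\leq K\epsilon^{2/3}\,\ell_g(\gamma).
$$
\end{lemma}

\begin{proof}
An arc passes within distance $r+K$ of the marked points of its triangle. For
$r>0$ this holds for one of its endpoints. For $r=0$, say $s\geq0$, the arc meets
the horocyclic arc $b_B=0$.

Fix a compact subset of $\tilde\Sigma$. All but finitely many of the triangles
that meet it belong to finitely many fans. In a fan, the marked points move off
to infinity at linear speed. So the number of these triangles with marked
points within distance $R$ of the compact set grows at most linearly in $R$.

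Our segment is covered by at most $K\ell_g(\gamma)$ translates of one compact
set, and different arcs lie in different triangles. This proves the first
claim. The second one follows by summation by parts.
\end{proof}

Below, $\epsilon_n$ denotes sequences that tend to $0$ and do not depend on
$\gamma$ or $a$.

\begin{lemma}
\label{lem:above}
We have
$T^{-1}\log\|F_a\|\leq|a|+K\min\bigl(\epsilon_n,(1+r)^{-3}\bigr)$.
\end{lemma}

\begin{proof}
For $i\geq j$, the entry $(F_a)_{ij}$ equals $e^{Tw(i,j)}$, where
\begin{equation}
\label{eq:w}
w(i,j):=W_n(i,j)-p_is+p_js'.
\end{equation}
By Proposition~\ref{prop:entries}(2) and the definition of $W$, we have
$w(i,j)\leq|a|+\epsilon_n$. Since $T^{-1}\log n\to0$, this gives the bound with
$\epsilon_n$.

For the other bound we may assume that $r\geq1$. One of $s,s'$ equals $-r$,
and $|s-s'|\leq|a|$. Thus $\|F_a\|\leq e^{T|a|}\,\|D(r)L_AD(-r)\|$. For $i>j$ and
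$t=p_j-p_i$, Proposition~\ref{prop:entries}(1) gives
$$
W_n(i,j)-rt\ \leq\ (Kt^{3/4}-rt/2)-rt/2\ \leq\ Kr^{-3}-r/n^2.
$$
So $\|D(r)L_AD(-r)\|\leq e^{KTr^{-3}}(1+n^2e^{-Tr/n^2})$. It remains to use
$T\geq n^4$.
\end{proof}

Let us now choose a path through the matrices $F_a$. Let $u$ be a random number,
uniformly distributed in $[-\frac{\pi}{2n},\frac{\pi}{2n}]$. If the axis crosses
an oriented leaf at the angle $\theta\in(0,\pi)$, then assign to this crossing
the index $i$ such that $\theta_i$ is nearest to $\theta+u$. We use the same $u$
for all crossings. Note that $|\theta_i-\theta|\leq\pi/n$. Let $e^{Tw_a}$ be the
entry of $F_a$ given by the indices at the two ends of $a$.

\begin{lemma}
\label{lem:below}
This entry is positive, and
$$
\E\,\bigl|w_a-|a|\bigr|\leq\frac{\pi}{n}\,|a|+K\min\bigl(\epsilon_n,(1+r)^{-3}\bigr).
$$
\end{lemma}

\begin{proof}
Let $\theta,\theta'$ be the angles at the two ends of the arc, and let $i,j$ be
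the indices. By the Gauss-Bonnet formula, $\theta-\theta'$ is the total absolute
curvature of the part of the triangle between the arc and the vertex $A$. Thus
$\theta>\theta'$ and $i\geq j$, so the entry is positive.

Put $p=\cos\theta$ and $p'=\cos\theta'$. The convex function $d$ has the gradient
$(-p,p')$ at $(s,s')$. Therefore
\begin{equation}
\label{eq:length}
|a|=W(p,p')-ps+p's'.
\end{equation}
By \eqref{eq:d}, we have $|s|+|s'|\leq|a|+2r$. Compare \eqref{eq:w} with
\eqref{eq:length}, using Proposition~\ref{prop:entries}(2) and the uniform
continuity of $W$. We get
\begin{equation}
\label{eq:shallow}
\bigl|w_a-|a|\bigr|\leq\epsilon_n+\frac\pi n\,(|a|+2r).
\end{equation}

Suppose that $r>0$. Since horoballs are convex, the arc lies in the cusp
$b_A\leq-r$. So $p'-p\leq\theta-\theta'\leq Ke^{-\kappa r}$. The expected value of
$\theta_i-\theta_j$ is at most $\theta-\theta'$. Hence
$\E(p_j-p_i)\leq Ke^{-\kappa r}$. One of $s,s'$ equals $-r$, and the other one
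differs from it by at most $|a|$. Thus \eqref{eq:w} and \eqref{eq:length} give
$$
\bigl|w_a-|a|\bigr|\leq|W_n(i,j)|+W(p,p')+r\,(p_j-p_i)+r\,(p'-p)+\frac\pi n\,|a|.
$$
By Proposition~\ref{prop:entries}(1), Jensen's inequality, and \eqref{eq:W}, we
obtain
\begin{equation}
\label{eq:deep}
\E\,\bigl|w_a-|a|\bigr|\leq Ke^{-\kappa r/2}+\frac\pi n\,|a|.
\end{equation}
For $r=0$, this inequality follows from \eqref{eq:shallow}.

The bound with $(1+r)^{-3}$ follows from \eqref{eq:deep}. The bound with
$\epsilon_n$ follows from \eqref{eq:shallow} for $r\leq\sqrt n$, and from
\eqref{eq:deep} for $r>\sqrt n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemmas~\ref{lem:above} and~\ref{lem:count},
$$
T^{-1}\log\lambda(F_\gamma)\leq\sum_aT^{-1}\log\|F_a\|
\leq(1+K\epsilon_n^{2/3})\,\ell_g(\gamma).
$$

The crossing angles converge as the leaves approach a closed leaf. So, for
almost all $u$, the index is constant near each crossing with a closed leaf.
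By Lemmas~\ref{lem:below} and~\ref{lem:count}, we can pick such a $u$ with
$$
\sum_a\bigl|w_a-|a|\bigr|\leq\Bigl(\frac\pi n+K\epsilon_n^{2/3}\Bigr)\,\ell_g(\gamma).
$$
The two ends of the fundamental segment have the same index $i$. All entries of
all factors are nonnegative, so the weight of this single path bounds the
corresponding entry of the product:
$$
\lambda(F_\gamma)\ \geq\ (F_\gamma)_{ii}\ \geq\ \exp\Bigl(T\sum_aw_a\Bigr).
$$
Thus $T^{-1}\log\lambda(F_\gamma)\geq(1-\pi/n-K\epsilon_n^{2/3})\,\ell_g(\gamma)$.
Neither error term depends on $\gamma$, and the theorem follows.
\end{proof}

\section{Further remarks}

\begin{remark}
We do not determine the whole closure of the union of the Hitchin components.
In particular, we do not know whether it contains all projective geodesic
currents. Our proof relies on the convexity of $d(s,s')$, which allows us to
recover the distance from its Legendre transform, and on the approximation by
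flat triangles. Neither is available for a general current.
\end{remark}

\begin{remark}
Theorem~\ref{th:main} concerns the extreme eigenvalues. If the axis of $\gamma$
is a closed leaf, then the logarithms of the moduli of all eigenvalues of
$\rho_n(\gamma)$, divided by $T_n\ell_g(\gamma)$, are the Chebyshev nodes
\eqref{eq:p}. So they follow the arcsine law in the limit. It would be
interesting to prove the same for every $\gamma$, by replacing single paths with
families of disjoint paths.
\end{remark}

\end{document}
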